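# Quasirandom gadgets and lifting to the number-on-forehead model

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We show that composition with a fixed gadget turns every two-party communication problem into a $k$-party number-on-forehead problem with the same deterministic complexity and essentially the same randomized complexity. No restriction is placed on interaction. The gadget can be a random one of linear length or an explicit one of exponential length. Exponential separations between quantum and randomized communication follow for every $k\ge3$. For three players, we also show that an explicit gadget of quadratic length lifts the relaxed partition bound with a polynomial loss.*

## §1. Introduction.

In the number-on-forehead model of Chandra, Furst and Lipton [CFL], $k$ players evaluate a function of $k$ inputs, and each player sees every input but one. The case $k=2$ is well understood. For $k\ge3$ the main source of strong lower bounds is the discrepancy method of Babai, Nisan and Szegedy [BNS]. It applies equally to deterministic, randomized and quantum protocols [LSS], so it cannot tell them apart. One would like instead to carry two-party lower bounds over to $k$ parties wholesale.

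Here is the natural way to try. Let $g(a,b)$ be a two-party problem with $a,b\in\{0,1\}^m$. Let $\Omega=(\{0,1\}^n)^{k-1}$, and call a function $G:\Omega\to\{0,1\}^m$ a *gadget* of *length* $n$. Define
$$(g\circ G)(a,\omega)=g(a,G(\omega)).$$
Player $0$ has $a$ on his forehead, and player $i\ge1$ has $\omega_i$. Player $0$ knows $G(\omega)$ and player $1$ knows $a$, so they can run any two-party protocol for $g$. The *lifting problem* asks for a gadget for which the players can do no better.

Yang and Zhang [YZ1] proved such a theorem for deterministic one-way protocols, and C. Wang [W] proved one for randomized one-way protocols. Both use explicit gadgets. For general protocols we know of no lifting theorem, even with a non-explicit gadget, although particular separations have been found:

- Beame, David, Pitassi and Woelfel [BDPW] separated deterministic from randomized protocols by a counting argument.
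- Kelley, Lovett and Meka [KLM] gave a strong explicit separation for three players, which Kelley and Lyu [KL] sharpened.
- An exponential quantum advantage was obtained for one-way protocols in [YZ2], and without that restriction by Wang, Wu and Yang [WWY]. As far as we know, the latter is confined to three players.

Our first result solves the lifting problem for every $k$. Identify $\{0,1\}^n$ with the field $\mathbb F_{2^n}$, and fix an $\mathbb F_2$-linear surjection $\pi:\mathbb F_{2^n}\to\{0,1\}^m$.

**Theorem 1.1.** *There is an absolute constant $C$ for which the following holds. Let $k\ge3$, let $m,t\ge1$ and let $0<\epsilon<1/2$.*

*(i) If $n\ge C(m+t+\log(k/\epsilon))$, then at least $99\%$ of all gadgets have the property below.*

*(ii) If $n\ge C2^k(m+8^t\epsilon^{-2})$, then so does the gadget $G(\omega)=\pi(\omega_1\cdots\omega_{k-1})$.*

*For every problem $g$, each $k$-party protocol for $g\circ G$ of length at most $t$ and error $e$ yields a two-party protocol for $g$ of the same length and error at most $e+\epsilon$.*

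Write $D_k$ for deterministic complexity, and $R_{k,e}$ for public-coin complexity with error $e$.

**Corollary 1.2.** *There is a constant $C'$ such that whenever $n\ge C'(m+\log k)$ there is a gadget $G$ satisfying, for every $g$ and $e$,*
$$D_k(g\circ G)=D_2(g),\qquad R_{2,e+4^{-m}}(g)\le R_{k,e}(g\circ G)\le R_{2,e}(g).$$

**Corollary 1.3.** *There is a constant $c>0$ such that the following hold for all large $n$, with at most $n$ bits on each forehead.*

*(i) If $3\le k\le2^{cn}$, then some $k$-party partial Boolean function has quantum complexity $O(\log n)$ and randomized complexity $\Omega(n^c)$.*

*(ii) If $3\le k\le\frac12\log n$, then an explicit one has quantum complexity $O(\log\log n)$ and randomized complexity $\Omega(\log n)$.*

For three players we can have a gadget that is both short and explicit, at the price of a weaker conclusion. For $x,y,z\in\mathbb F_{2^n}$ with $z\ne0$, put
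$$g^*(x,y,z)=g(\pi(xz),\pi(yz)).$$
Consider collections of non-negatively weighted rectangles, each labelled with an output. Require that every pair $(a,b)$ is covered with total weight at most $1$, and with weight at least $1-e$ by rectangles whose labels are acceptable at $(a,b)$. Let $\rho_e(g)$ be the least total weight of such a collection. It is at least the relaxed partition bound of [KLLRX], which in turn dominates the corruption and smooth rectangle bounds.

**Theorem 1.4.** *For every $\delta>0$ there is $K$ such that, if $n\ge Km^2$, then every problem $g$ and every $e$ satisfy*
$$\log\rho_{e+\delta}(g)\le2\bigl(R_{3,e}(g^*)+K\bigr)^4.$$

Two of our steps have counterparts in Gowers's paper on hypergraph regularity [G1]. There, octahedral quasirandomness allows one to count inside a sparse structure as though it were the whole space. Also, an average of many lower-order functions is replaced by a small random sample of them ([G1], Lemmas 6.2 and 6.7). We argue similarly on a fibre of $G$. The outcome is a dense model theorem of the kind introduced by Green and Tao [GT], proved by duality as in [G2] and [RTTV]. The difference is that the object being modelled is a player's whole strategy.

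Theorem 1.1 and its corollaries are proved in §§4–5. Theorem 1.4 comes from a counting lemma and a regularity lemma in §§6–8.

## §2. A protocol with a single interesting bit.

This section is only motivation. Write $\Omega_b=G^{-1}(b)$. Suppose that player $0$ sends one bit, after which the others confer and accept or reject. Let $A_{a,i}(\omega)$ be $1$ if they accept after hearing the bit $i$, and $0$ otherwise.

Alice, who holds $a$, and Bob, who holds $b$, would like to run this protocol at a random point of $\Omega_b$. Alice does not know $b$, so they use a public random point of $\Omega$ instead. Bob then needs a rule for choosing his bit at points outside his fibre.

Suppose that $a$ has a known distribution, and that Bob merely wants Alice to accept at least as often as in the real protocol. His best rule achieves the mean over $\Omega$ of
$$v(\omega)=\max_i\mathbb E_aA_{a,i}(\omega).$$
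The real protocol achieves at most the mean of $v$ over $\Omega_b$. So it is enough for these two means to be close.

The function $v$ depends non-linearly on exponentially many sets, so a discrepancy estimate does not apply to it directly. However, a small sample of values of $a$ gives a good approximation to $v$, and the approximation is simple enough for $\Omega_b$ to be quasirandom with respect to it. The minimax theorem then supplies one rule that works for all $a$ and all events at once.

For a general protocol, the maximum is taken over strategies rather than bits.

## §3. Definitions and conventions.

**3.1. Problems and protocols.** Logarithms are to base 2, and $q=2^m$. A *problem* $g$ assigns a non-empty set of acceptable outputs to each pair $(a,b)$. This covers total functions, partial functions and search problems.

A *deterministic protocol of length $t$* specifies, for each binary string of length less than $t$ (a *history*), who speaks next. It also specifies the bit sent, as a function of what that player sees. The output is a function of the *transcript* $\tau\in\{0,1\}^t$. A randomized protocol is a publicly chosen random deterministic one, and its error is measured on the worst input. Clearly $D_2(g)\le2m$.

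A *cylinder intersection* in a product of sets is an intersection of sets, each of whose indicator functions ignores some coordinate. We identify sets with their indicator functions. A product of cylinder intersections is again a cylinder intersection.

**3.2. Strategies and value functions.** Fix $t$ and $\epsilon$, and put
$$L=\lceil4^{t+1}\epsilon^{-2}\rceil,\qquad J=2^tL\le5\cdot8^t\epsilon^{-2}.$$
Let $P$ be a set of histories, to be thought of as those at which player $0$ speaks. A *strategy* is a map $\sigma:P\to\{0,1\}$. A transcript $\tau$ *follows* $\sigma$ if each prefix $h\in P$ of $\tau$ is succeeded in $\tau$ by the bit $\sigma(h)$.

A *value function* is a function $\phi:\Omega\to[0,1]$ of the form
$$\phi(\omega)=\max_\sigma\ \frac1L\sum_{\tau\text{ follows }\sigma}\ \sum_{j=1}^LT_{j,\tau}(\omega),$$
for some $P$ and some $J$ cylinder intersections $T_{j,\tau}\subset\Omega$, which may be empty.

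**3.3. Quasirandom gadgets.** We call $G$ *$(t,\epsilon)$-quasirandom* if every fibre $\Omega_b$ is non-empty and
$$|\mathbb E_{\Omega_b}\phi-\mathbb E_\Omega\phi|\le\epsilon/2$$
for every $b$ and every value function $\phi$.

## §4. The simulation lemma.

Fix a deterministic $k$-party protocol $\Pi$ of length $t$, and let $P$ be the set of histories at which player $0$ speaks. Let $\tau(\sigma,a,\omega)$ be the transcript obtained when player $0$ uses the strategy $\sigma$ and the others behave as $\Pi$ prescribes on $(a,\omega)$.

Player $0$ does not see $a$. So the true transcript is $\Pi(a,\omega)=\tau(\sigma_\omega,a,\omega)$ for a strategy $\sigma_\omega$ that depends only on $\omega$.

**Lemma 4.1.** *Let $G$ be $(t,\epsilon)$-quasirandom. For each $b$ there is a random map $S_b$ from $\Omega$ to the set of strategies such that, for every $a$ and every set $\mathcal E$ of transcripts,*
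$$\mathbb P_{S_b,\ \omega\in\Omega}\bigl[\tau(S_b(\omega),a,\omega)\in\mathcal E\bigr]\ \ge\ \mathbb P_{\omega\in\Omega_b}\bigl[\Pi(a,\omega)\in\mathcal E\bigr]-\epsilon .$$

**Proof.** By the minimax theorem it suffices to fix a distribution $\lambda$ on pairs $(a,\mathcal E)$ and find one map $S$ for which the inequality holds on average over $\lambda$. Put
$$v(\omega)=\max_\sigma\mathbb P_{(a,\mathcal E)\sim\lambda}[\tau(\sigma,a,\omega)\in\mathcal E],$$
and let $S(\omega)$ attain the maximum. The left-hand probability then averages to $\mathbb E_\Omega v$. The right-hand one averages to at most $\mathbb E_{\Omega_b}v$, because $\sigma_\omega$ is one of the strategies in the maximum. So we need only show that $\mathbb E_\Omega v\ge\mathbb E_{\Omega_b}v-\epsilon$.

Let $T_{a,\tau}$ be the set of $\omega$ with the following property: each bit of $\tau$ that belongs to one of the players $1,\dots,k-1$ is the bit that this player would send on input $(a,\omega)$, given the preceding bits. Player $i$ ignores $\omega_i$, so $T_{a,\tau}$ is a cylinder intersection. We have $\tau(\sigma,a,\omega)=\tau$ exactly when $\tau$ follows $\sigma$ and $\omega\in T_{a,\tau}$. Therefore
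$$v(\omega)=\max_\sigma\sum_{\tau\text{ follows }\sigma}w_\tau(\omega),\qquad\text{where } w_\tau(\omega)=\mathbb E_\lambda\bigl[1_{\mathcal E}(\tau)T_{a,\tau}(\omega)\bigr].$$

Take $L$ independent samples from $\lambda$, and define $v'$ and $w'_\tau$ in the same way from their empirical distribution. Then $v'$ is a value function.

For each $\omega$ we have $|v-v'|\le\sum_\tau|w_\tau-w'_\tau|$. Each $w'_\tau(\omega)$ has mean $w_\tau(\omega)$ and variance at most $1/(4L)$. So the expectation of $|v(\omega)-v'(\omega)|$ is at most $2^t/(2\sqrt L)\le\epsilon/4$. Hence some sample satisfies
$$\mathbb E_\Omega|v-v'|+\mathbb E_{\Omega_b}|v-v'|\le\epsilon/2 .$$
By quasirandomness, the two means of $v'$ differ by at most $\epsilon/2$. The lemma follows. $\square$

**Corollary 4.2.** *A $(t,\epsilon)$-quasirandom gadget has the property asserted in Theorem 1.1.*

**Proof.** Alice and Bob use their public coins to choose the deterministic protocol $\Pi$ and a uniform point $\omega\in\Omega$. Alice plays the parts of players $1,\dots,k-1$ on $(a,\omega)$, and Bob uses the strategy $S_b(\omega)$.

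Apply Lemma 4.1 with $\mathcal E$ the set of transcripts whose output is acceptable at $(a,b)$, and average over $\Pi$. The success probability is at least $1-e-\epsilon$.

A protocol shorter than $t$ can first be padded with zeros sent by player $1$. Alice then omits the padding. $\square$

## §5. Gadgets that are quasirandom.

Put $\gamma=\epsilon/(8q)$. Suppose that
$$\bigl|\mathbb E_\Omega(1_{\Omega_b}-q^{-1})\phi\bigr|\le\gamma\tag{1}$$
for every $b$, whenever $\phi$ is a value function or the constant $1$. Then $\Omega_b$ has density at least $1/(2q)$, and $|\mathbb E_{\Omega_b}\phi-\mathbb E_\Omega\phi|\le2\gamma\cdot2q=\epsilon/2$. So (1) implies quasirandomness.

**Proof of Theorem 1.1 (i).** There are at most $2^{(k-1)|\Omega|/2^n}$ cylinder intersections and at most $2^{2^t}$ choices of $P$. So there are at most $2^{Jk|\Omega|/2^n+1}$ functions $\phi$ to consider.

For a uniformly random $G$, Hoeffding's inequality shows that (1) fails for a given $b$ and $\phi$ with probability at most $2\exp(-2\gamma^2|\Omega|)$. The total failure probability is therefore below $1/100$ once $2\gamma^22^n\ge Jk+m+9$. This holds if $C$ is large enough. $\square$

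**Proof of Theorem 1.1 (ii).** We use the standard octahedral estimate, which goes back to [BNS]. Let $h:\Omega\to\mathbb R$, and let $T$ be a cylinder intersection. One application of Cauchy–Schwarz for each coordinate gives
$$|\mathbb E\,hT|^{2^{k-1}}\le\operatorname{Oct}(h)=\mathbb E_{\omega^0,\omega^1}\prod_{u\in\{0,1\}^{k-1}}h(\omega_1^{u_1},\dots,\omega_{k-1}^{u_{k-1}}).$$
Take $h=\chi(\omega_1\cdots\omega_{k-1})$, where $\chi$ is a non-trivial additive character. Then $\operatorname{Oct}(h)=\mathbb E\,\chi\bigl(\prod_i(\omega_i^0+\omega_i^1)\bigr)$. This is the probability that one of the first $k-2$ factors vanishes, which is at most $k2^{-n}$.

The function $1_{\Omega_b}-q^{-1}$ is $q^{-1}$ times a signed sum of $q-1$ such functions $h$. Hence
$$|\mathbb E(1_{\Omega_b}-q^{-1})T|\le(k2^{-n})^{2^{1-k}}.$$

A value function is a $[0,1]$-valued function of $J$ cylinder intersections $T_1,\dots,T_J$. Write it as a sum over atoms, and multiply out the factors $1-T_i$. This expresses it as a linear combination of cylinder intersections whose coefficients have absolute sum at most $3^J$.

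So (1) holds if $3^J(k2^{-n})^{2^{1-k}}\le\gamma$. This follows from the hypothesis on $n$. $\square$

**Proof of Corollary 1.2.** The upper bounds were noted in §1, and show that all the complexities concerned are at most $2m$. Apply Theorem 1.1 (i) with $t=2m$ and $\epsilon=4^{-m}/2$. This gives the randomized lower bound.

A deterministic $k$-party protocol gives a two-party protocol that errs with probability at most $\epsilon$ on each of the $4^m$ inputs. So some fixing of the coins makes no errors at all. $\square$

**Proof of Corollary 1.3.** We use the theorem of Klartag and Regev [KR] on the discretized vector-in-subspace problem. It gives explicit partial Boolean functions $g_N$, on inputs of $m=N^{O(1)}$ bits, with one-way quantum complexity $O(\log N)$ and randomized complexity $\Omega(N^{1/3})$. By repetition, the lower bound holds for error $0.4$. Players $0$ and $1$ can run the quantum protocol for $g_N\circ G$.

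For (i), take $N$ to be a small power of $n$ and apply Corollary 1.2.

For (ii), take $N=\lceil(\log n)^3\rceil$, $\epsilon=0.05$ and $t=\lfloor c\log n\rfloor$. Choose $c$ so small that $t<R_{2,0.4}(g_N)$ and $8^t\le n^{1/3}$. Since $2^k\le n^{1/2}$, Theorem 1.1 (ii) applies for large $n$. It rules out a protocol of length $t$ and error $1/3$. $\square$

## §6. A counting lemma for spread functions.

We turn to Theorem 1.4, where we cannot afford the factor $3^J$. The ingredients of this section are known. The definition of spreadness and Lemma 6.1 are adapted from [KL]. The positivity and decoupling steps in Lemma 6.2 come from [KM] and [KLM]. We give proofs because we need different exponents in the two variables.

Let $S$ and $Y$ be finite probability spaces in which every point has positive measure. We write $\mu$ for both measures. A function $f\ge0$ on $S\times Y$ is *$(r,s)$-spread with constant $\kappa$* if
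$$\mathbb E\,f(u,y)1_A(u)1_B(y)\le\kappa\,\mu(A)^{1-1/r}\mu(B)^{1-1/s}$$
for all $A\subset S$ and $B\subset Y$. We write
$$\bar f(u)=\mathbb E_yf(u,y),\qquad\Gamma_f(u,u')=\mathbb E_yf(u,y)f(u',y).$$

If $\kappa=1$ and $\mathbb Ef=1$, then
$$\text{every row has mean at least }1-1/r,\text{ and every column has mean at least }1-1/s.\tag{2}$$
To see this for rows, take $A=S\setminus\{u\}$ and $B=Y$, and use $(1-\alpha)^{1-1/r}\le1-\alpha(1-1/r)$. Columns are treated in the same way.

**Lemma 6.1.** *If $0\le f\le\Delta$ and $f$ is $(2p,s)$-spread with constant $\kappa\ge1$, then $\|\Gamma_f\|_p\le4^{1/p}\kappa^2\Delta^{1/s}$.*

**Proof.** Suppose that $\psi\ge0$ satisfies $\mathbb E\psi1_A\le c\,\mu(A)^{1-1/(2p)}$ for all $A$. Then $\mu(\psi>\lambda)\le(c/\lambda)^{2p}$, and integration gives $\mathbb E\psi^p\le2c^p$. In particular, $\mathbb E\bar f^{\,p}\le2\kappa^p$.

Now fix $u'$ and let $\psi=\Gamma_f(\cdot,u')$. Decompose $f(u',\cdot)$ into its level sets. By concavity,
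$$\int_0^\Delta\mu\bigl(f(u',\cdot)>\lambda\bigr)^{1-1/s}\,d\lambda\le\Delta^{1/s}\bar f(u')^{1-1/s}.$$
So we may take $c=\kappa\Delta^{1/s}\bar f(u')^{1-1/s}$. Averaging over $u'$, and using $\mathbb E\bar f^{\,p(1-1/s)}\le2\kappa^p$, we obtain $\mathbb E\Gamma_f^p\le4\kappa^{2p}\Delta^{p/s}$. $\square$

**Lemma 6.2.** *For every $\theta>0$ there is an integer $c\ge2$ with the following property. Let $\ell\ge2$ be even, let $r=2c\ell$, let $\Delta\ge2$ and let $s'\ge s\ge c\log\Delta$.*

*Let $f:X\times Y\to[0,\Delta]$ be $(r,s')$-spread with constant $2$. Let $h:W\times Y\to[0,\Delta]$ have mean $1$ and be $(r,s)$-spread with constant $1$. Then*
$$\xi(x,w)=\mathbb E_yf(x,y)\bigl(h(w,y)-1\bigr)$$
*satisfies $\|\xi\|_\ell\le\theta/2$.*

**Proof.** Put $p=c\ell$ and $Q=8^{1/c}$. Lemma 6.1 gives $\|\Gamma_h\|_p\le Q$ and $\|\Gamma_f\|_p\le4Q$. Let
$$H(w,w')=\mathbb E_y(h(w,y)-1)(h(w',y)-1).$$
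By (2), $H\le\Gamma_h-1+1/p$.

Let $j=\ell+1$. For $u\ge0$ we have $(1+u)^p\ge\binom pju^j\ge(pu/j)^j$. Taking $u=(\Gamma_h/Q-1)_+$ gives $\|(\Gamma_h-Q)_+\|_j\le Qj/p$. Thus
$$\|H_+\|_j\le Qj/p+(Q-1)+1/p=O(1/c).$$
On the other hand,
$$\mathbb EH^j=\mathbb E_{y_1,\dots,y_j}\Bigl(\mathbb E_w\prod_i(h(w,y_i)-1)\Bigr)^2\ge0.$$
Since $j$ is odd, it follows that $\mathbb E|H|^j\le2\,\mathbb EH_+^j$. So $\|H\|_\ell=O(1/c)$.

Finally, by Cauchy–Schwarz,
$$\mathbb E\xi^\ell=\mathbb E_{y_1,\dots,y_\ell}\Bigl(\mathbb E_x\prod_if(x,y_i)\Bigr)\Bigl(\mathbb E_w\prod_i(h(w,y_i)-1)\Bigr)\le(\mathbb E\Gamma_f^\ell)^{1/2}(\mathbb EH^\ell)^{1/2}.$$
Hence $\|\xi\|_\ell=O(c^{-1/2})$, which is at most $\theta/2$ for large $c$. $\square$

## §7. A regularity lemma for paths of length two.

We begin by decomposing a single function. Write $\delta_f(A,B)$ for the mean of $f$ on $A\times B$.

**Lemma 7.1.** *Let $f\ge0$ be defined on $S\times Y$, and let $d'\ge1$. Suppose that every rectangle satisfies*
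$$\delta_f(A,B)\le2\qquad\text{or}\qquad\delta_f(A,B)\,\mu(A)^{1/r}\mu(B)^{1/s}\le2^{-d'}.$$
*Then $f=f_0+\sum_{i\ge1}f_i$, where all terms are non-negative, $\mathbb Ef_0\le2^{-d'}$, and the following hold.*

*(i) For $i\ge1$, $f_i$ is supported on a rectangle $S_i\times Y_i$, and its mean $\delta_i$ there lies in $(2^{-d'},2]$.*

*(ii) On that rectangle, with the conditional measures, $f_i/\delta_i$ is $(r,s)$-spread with constant $1$.*

*(iii) $\mu(S_i)\ge2^{-(d'+1)r}$, $\mu(Y_i)\ge2^{-(d'+1)s}$ and $\sum_i\mu(S_i)\mu(Y_i)\le d'+2$.*

**Proof.** While the remaining function $h$ has mean greater than $2^{-d'}$, choose $S_i\times Y_i$ to maximize $\delta_h(A,B)\mu(A)^{1/r}\mu(B)^{1/s}$. Let $f_i$ be the restriction of $h$ to this rectangle, and subtract it from $h$.

The maximum is at least $\mathbb Eh>2^{-d'}$. So the hypothesis gives $\delta_i\le2$, and (i) and the first two bounds of (iii) follow. Maximality is exactly (ii).

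Since $\delta_i\ge\mathbb Eh$, the step multiplies $\mathbb Eh$ by at most $1-\mu(S_i)\mu(Y_i)$. Initially $\mathbb Eh\le2$, so the areas of all but the last rectangle sum to at most $(d'+1)\ln2$. $\square$

Now let $X=Y=\mathbb F_{2^n}$ and $Z=\mathbb F_{2^n}\setminus\{0\}$, with uniform measures. Put $\Lambda_a(x,z)=q\,1[\pi(xz)=a]$. Then $\mathbb E_x\Lambda_a(x,z)=1$ for every $z\in Z$.

The function $\Lambda_a-1$ is a signed sum of $q-1$ functions $\chi(xz)$. For each non-trivial character $\chi$, the functions $x\mapsto\chi(xz)$ are orthonormal. So by Bessel's inequality, whenever $|\phi|,|\psi|\le1$,
$$\bigl|\mathbb E_{x,z}(\Lambda_a(x,z)-1)\phi(x)\psi(z)\bigr|\le\eta:=q\,2^{1-n/2}.\tag{3}$$

Let $\nu$ be any distribution of $b$. Let $W$ be the space of pairs $w=(z,b)$, where $z$ is uniform and $b$ is independent with law $\nu$. Put $\Lambda(w,y)=\Lambda_b(y,z)$. Averaging over $b$ shows that (3) also holds for $\Lambda$ on $W\times Y$.

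The next result is modelled on the decomposition of a product of dense matrices in [AFKLM]. Here one factor lives in the sparse set $\operatorname{supp}\Lambda$, of density $2^{-m}$, and it is essential that the bound in (ii) does not depend on $m$. We arrange this by paying for the sparseness only in the variable $y$. Unequal exponents are used for a related purpose in [JLLOS].

Implied constants in the rest of the paper depend only on $\epsilon$.

**Theorem 7.2.** *For every $0<\epsilon<1/2$ there is $K$ such that the following holds whenever $K\le d\le m^{1/4}$ and $n\ge Km^2$, with $d$ an integer. Let $0\le F\le1$ on $X\times Y$, let $0\le V\le\Lambda$ on $W\times Y$, and let $\Phi(x,w)=\mathbb E_yF(x,y)V(w,y)$. Then there are non-negative functions $\tilde\Phi$ and $\Psi$ on $X\times W$ with these properties.*

*(i) $|\Phi-\tilde\Phi|\le\epsilon\tilde\Phi+\Psi$ everywhere.*

*(ii) $\tilde\Phi=\sum_ic_i\phi_i(x)\psi_i(w)$, where $0\le\phi_i,\psi_i\le1$, $c_i\ge0$ and $\sum_ic_i\le2^{d^4}$.*

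*(iii) $\mathbb E\Psi\le7\cdot4^{-d}$. Moreover, $\Psi$ is a linear combination of products $\phi(x)\psi(w)$ with $|\phi|,|\psi|\le1$, whose coefficients have absolute sum $2^{O(m^2)}$.*

**Proof.** Let $\theta=\epsilon/8$, and take $c$ from Lemma 6.2. Set
$$\ell=2d,\qquad r=2c\ell,\qquad d'=\lceil d^{3/2}\rceil,\qquad s=c(m+d'),\qquad s'=(d'+1)s.$$
Note that $s\ge r$.

A *system* consists of sets $X'\subset X$, $Y'\subset Y$ and $W'\subset W$, together with a function $0\le F'\le1$ supported on $X'\times Y'$ and a function $0\le V'\le\Lambda$ supported on $W'\times Y'$. Write $[F',V'](x,w)=\mathbb E_{y\in Y}F'(x,y)V'(w,y)$. The *mass* of the system is $\mathbb E[F',V']$, and its *volume* is $\mu(X')\mu(Y')\mu(W')$.

We start from $(X,Y,W,F,V)$, which has volume $1$ and mass at most $1$. For $2d$ generations we replace every current system by new ones, as follows.

*Step 1: splitting.* Apply Lemma 7.1 to $F'$ on $X'\times Y'$ with exponents $(r,s')$. This gives $F_0$ and pieces $F_i$ of mean $\delta_i$ on rectangles $X_i\times Y_i$.

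For each $i\ge1$, apply the lemma to the restriction of $V'$ to $W'\times Y_i$, with exponents $(r,s)$. This gives $V_{i0}$ and pieces $V_{ij}$ of mean $\delta_{ij}$ on rectangles $W_{ij}\times Y_{ij}$. Then
$$[F',V']=[F_0,V']+\sum_{i\ge1}[F_i,V_{i0}]+\sum_{i,j\ge1}[F_i,V_{ij}].\tag{4}$$
The new systems will live on the sets $(X_i,Y_{ij},W_{ij})$. By Lemma 7.1 (iii) and induction, all the sets that arise satisfy
$$\mu(X'),\ \mu(W')\ge2^{-O(d^{7/2})},\qquad\mu(Y')\ge2^{-O(d^4m)}\ge2^{-O(m^2)}.\tag{5}$$

We must check the hypothesis of Lemma 7.1 for $V'$. On a rectangle of absolute measure at least $\eta$, the mean of $\Lambda$ is at most $2$, by (3). A smaller rectangle has measure at most $\eta2^{O(m^2)}$ relative to $W'\times Y_i$, by (5). For large $K$ we have $q(\eta2^{O(m^2)})^{1/s}\le2^{-d'}$, so the second alternative holds for that rectangle.

*Step 2: counting.* Fix $i,j\ge1$. Let $f=F_i/\delta_i$ on $X_i\times Y_{ij}$, and let $h=V_{ij}/\delta_{ij}$ on $W_{ij}\times Y_{ij}$. Both are bounded by $\Delta=2^{m+d'}$.

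Since $\mu(Y_{ij})/\mu(Y_i)\ge2^{-s'}$, restricting $F_i$ to $Y_{ij}$ multiplies its spreadness constant by at most $2$. So Lemma 6.2 applies. On $X_i\times W_{ij}$ it gives
$$[F_i,V_{ij}]=c_{ij}\bigl(\bar f(x)+\xi(x,w)\bigr),\qquad c_{ij}=\mu(Y_{ij})\delta_i\delta_{ij},\qquad\|\xi\|_\ell\le\theta/2.$$

Put $m_{ij}=c_{ij}\mu(X_i)\mu(W_{ij})$. Then $\sum_jm_{ij}\le\delta_i\mu(X_i)\,\mathbb E(V'1_{Y_i})$. By (2), every $y\in Y_i$ satisfies $\mathbb E_{x\in X}F_i(x,y)\ge\delta_i\mu(X_i)/2$. Therefore
$$\sum_{i,j}m_{ij}\le2\sum_{i\ge1}\mathbb E[F_i,V']\le2\,\mathbb E[F',V'].\tag{6}$$

*Step 3: sorting the rows.* Call $x\in X_i$ *good* for $(i,j)$ if $\bar f(x)\ge1/8$. For good $x$,
$$|\xi|\le\theta+(\xi/\theta)^\ell\le\epsilon\bar f(x)+(\xi/\theta)^\ell.$$
We add $c_{ij}\bar f(x)1_{\rm good}(x)1_{W_{ij}}(w)$ to $\tilde\Phi$. We add $c_{ij}(\xi/\theta)^\ell1_{X_i}(x)1_{W_{ij}}(w)$ to $\Psi$; this term has mean at most $4^{-d}m_{ij}$.

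The other rows of $F_i$, restricted to $Y_{ij}$, form a new system with $V_{ij}$ on $(X_i,Y_{ij},W_{ij})$. Its mass is at most $(1/8+\theta/2)m_{ij}\le m_{ij}/4$. By (6), the new systems have at most half the mass of the old one in total. By Lemma 7.1 (iii), they have at most $(d'+2)^2$ times its volume.

We also add to $\Psi$ the terms of (4) that involve $F_0$ or $V_{i0}$. By (3), the mean of $[F_0,V']$ is at most $2^{-d'}$ times the volume, plus $\eta$. The means of the $[F_i,V_{i0}]$ sum to at most $(d'+2)2^{-d'}$ times the volume.

*Step 4: adding up.* After $2d$ generations, add the functions $[F',V']$ of the surviving systems to $\Psi$. Their total mass is at most $4^{-d}$. Property (i) now holds by construction.

The total volume of all the systems is at most $2(d'+2)^{4d}\le2^{d'/2}$, since $d$ is large. By (5) and Lemma 7.1 (iii), the number of systems and pieces is $2^{O(m^2)}$.

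Each term of $\tilde\Phi$ is a product of non-negative functions of $x$ and of $w$, and is bounded by $2\mu(Y_{ij})$. By (5), these bounds sum to at most $2^{d'/2+O(d^{7/2})}\le2^{d^4}$. This proves (ii).

The masses of the successive generations sum to at most $2$. So (6) gives
$$\mathbb E\Psi\le4\cdot4^{-d}+(d'+3)2^{-d'/2}+\eta2^{O(m^2)}+4^{-d}\le7\cdot4^{-d}.$$

Finally, each function $[F',V']$ is an average of products $\phi(x)\psi(w)$ bounded by $q$. Expanding the power shows that $(\xi/\theta)^\ell$ is an average of such products bounded by $(\Delta^2/\theta)^\ell=2^{O(dm)}$. This proves (iii). $\square$

## §8. The proof of Theorem 1.4.

For a cylinder intersection $T\subset X\times Y\times Z$, put
$$M_T(a,b)=\mathbb E_{x,y,z}T(x,y,z)\Lambda_a(x,z)\Lambda_b(y,z).$$
This is the probability of $T$ given that $\pi(xz)=a$ and $\pi(yz)=b$.

**Lemma 8.1.** *Let the parameters be as in Theorem 7.2, with $K$ enlarged if necessary. For every $T$ there is a non-negative combination $\tilde M$ of rectangles, of total weight at most $2^{d^4}$, such that $|M_T-\tilde M|\le\epsilon\tilde M+2^{-d}$ at every $(a,b)$.*

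**Proof.** The admissible $\tilde M$ form a compact convex set, and $|M_T-\tilde M|-\epsilon\tilde M$ is convex in $\tilde M$. By the minimax theorem, it is enough to obtain the inequality on average over an arbitrary distribution $\lambda$ of $(a,b)$. Let $\nu$ be the marginal of $b$.

Write $T=F(x,y)U(x,z)V_0(y,z)$, and apply Theorem 7.2 to $F$ and $V(w,y)=V_0(y,z)\Lambda_b(y,z)$. For $b$ in the support of $\nu$ we have
$$M_T(a,b)=\mathbb E_{x,z}\Lambda_a(x,z)U(x,z)\Phi(x,(z,b)).$$
Define $\tilde M$ by the same formula with $\tilde\Phi$ in place of $\Phi$, and let it be $0$ for other $b$. Then
$$\tilde M(a,b)=\sum_ic_i\,\mathbb E_z\Bigl[\bigl(\mathbb E_x\Lambda_a(x,z)U(x,z)\phi_i(x)\bigr)\,\psi_i(z,b)\Bigr].$$
For fixed $i$ and $z$, the expression in square brackets is a $[0,1]$-valued function of $a$ times a $[0,1]$-valued function of $b$. It is therefore a convex combination of rectangles, so $\tilde M$ is admissible.

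By parts (i) and (iii) of Theorem 7.2, together with (3),
$$|M_T-\tilde M|-\epsilon\tilde M\le\mathbb E_{x,z}\Lambda_a(x,z)\Psi(x,(z,b))\le\mathbb E_{x,z}\Psi(x,(z,b))+\eta2^{O(m^2)}.$$
The right-hand side does not involve $a$. Its average over $\lambda$ is at most $8\cdot4^{-d}\le2^{-d}$. $\square$

To prove Theorem 1.4 we may assume that $\delta<1$. Put $\epsilon=\delta/4$, and take an integer $K\ge\log(1/\epsilon)$ that is large enough for Lemma 8.1. Consider a protocol for $g^*$ of length $t$ and error $e$, and let $d=t+K$.

If $d>m^{1/4}$, then covering by single points gives $\log\rho_{e+\delta}(g)\le2m\le2d^4$, and we are done. So assume that $d\le m^{1/4}$.

For each fixing of the coins, the $2^t$ transcripts partition $X\times Y\times Z$ into cylinder intersections. Apply Lemma 8.1 to each of them, and label the resulting rectangles with the output of that transcript. Average over the coins, and multiply all the weights by $(1-\epsilon)/(1+\epsilon)$.

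Since $2^{t-d}\le\epsilon$, every $(a,b)$ is covered with total weight at most $1$. The acceptable rectangles cover it with weight at least
$$(1-e-\epsilon)\,\frac{1-\epsilon}{(1+\epsilon)^2}\ \ge\ 1-e-\delta,$$
where we assume, as we may, that $e+\delta<1$. The total weight is at most $2^{t+d^4}\le2^{2d^4}$. This completes the proof. $\square$

## Concluding Remarks.

Theorem 1.4 applies to total functions as well as partial ones. For example, Chattopadhyay, Mande and Sherif [CMS] give a total Boolean function $g(a,b)=h(a+b)$ on $\binom v2$ bits with two properties. The Fourier coefficients of $h$ have absolute sum at most $v$, and the corruption bound of $g$ is $\Omega(v)$ at some constant error. The function $g^*$ is then a combination of products $\phi(x,z)\psi(y,z)$ of $\pm1$-valued functions, with coefficients of absolute sum at most $v$. Nevertheless, it needs $\Omega(v^{1/4})$ bits of randomized three-party communication.

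Two things are not proved here. For $k\ge4$ we have no gadget that is both explicit and of polynomial length, which is why the lower bound in Corollary 1.3 (ii) is only logarithmic. For $k=3$, our short explicit gadget lifts $\rho$ rather than randomized complexity itself. An explicit $(t,\epsilon)$-quasirandom gadget of polynomial length would remove both limitations. However, value functions are acceptance probabilities of interactive proofs with player $0$ as the prover, so we expect such a gadget to be hard to find.
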